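\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\sm}{\sqrt\mu}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\title{Self-Sustained Oscillations for the Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

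\begin{document}

\begin{abstract}
Continuing the study of nonequilibrium states of a rarefied gas by Esposito,
Lebowitz, Marra, Arkeryd, Nouri, and others, we show that the hard sphere
Boltzmann equation with diffuse reflection and time-independent data can have
nonstationary time-periodic solutions. The gas lies between two resting walls of
equal temperature and is driven along them by a constant force. For every
sufficiently large Reynolds number, and all Knudsen numbers small enough in terms
of it, the laminar state is spectrally unstable and there exist nonnegative
periodic traveling waves of nonzero speed. In particular, a steadily driven gas need
not approach a steady state. The construction is uniform in the Knudsen number,
and yields Tollmien--Schlichting waves in the hydrodynamic limit.
\end{abstract}

\maketitle

\section{Introduction}
In this paper, we take up the question whether a dilute gas subjected to steady
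driving must settle into a steady state. For an isolated gas, relaxation is
dictated by the $H$-theorem; see \cite{DV} for a quantitative version. For a
driven gas exchanging heat with its walls, entropy is no longer a Lyapunov
functional, and the long-time behavior is understood mainly close to equilibrium;
see the survey \cite{EM}.

We show that the answer is negative, already for hard spheres falling between
two parallel plates. This system possesses exact solutions in which density,
momentum, and energy form a periodic pattern traveling along the plates for all
time.

\bigskip

The model is the Boltzmann equation in the diffusive scaling,
\begin{equation}\label{B}
\e\partial_tF+v_1\partial_xF+v_2\partial_yF+\e^2\gamma\,\partial_{v_1}F
=\e^{-1}Q(F,F),
\end{equation}
for $x\in\RR$, $y\in I:=(-1,1)$, $v\in\RR^3$. Here $\e>0$ is the Knudsen number,
$\gamma>0$ is a constant, and
\[
Q(F,G)=\int_{\RR^3}\int_{S^2}|(v-v_*)\cdot n|\,
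\big(F(v')G(v_*')-F(v)G(v_*)\big)\,dn\,dv_*,
\]
with $v'=v-((v-v_*)\cdot n)n$ and $v_*'=v+v_*-v'$. The walls are at rest, have
unit temperature, and reflect diffusely: with
$\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$,
\begin{equation}\label{BC}
F|_{y=\pm1}(v)=\sqrt{2\pi}\,\mu(v)\int_{\pm w_2>0}F|_{y=\pm1}(w)\,|w_2|\,dw
\qquad\text{for }\pm v_2<0.
\end{equation}

Laminar steady states in this geometry were constructed by Esposito, Lebowitz,
and Marra \cite{ELM}. Under weak driving, steady states are known to exist and to
attract nearby solutions in a number of settings \cite{EGKM1,EGKM2,DLY}. The
results closest to ours concern stronger driving. Arkeryd and Nouri \cite{AN}
obtained a bifurcation of Taylor--Couette type, and Arkeryd, Esposito, Marra, and
Nouri \cite{AEMN} treated Rayleigh--B\'enard rolls. In both cases the new states
are again steady. For the Navier--Stokes equations, on the other hand,
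bifurcation to time-periodic flow is classical \cite{JS}. We are not aware of an
earlier proof that it occurs for the Boltzmann equation.

\begin{remark}
Time-periodic solutions of other kinds are well known. They can be produced by
time-periodic forcing \cite{U,DUYZ}. In a harmonic potential there are oscillating
local Maxwellians, which go back to Boltzmann and produce no entropy \cite{C}.
Also, a steady cellular flow looks periodic in a frame in which the walls move.
Our concern is with oscillations whose frequency is selected by the gas itself, in
a dissipative system with walls at rest.
\end{remark}

\subsection{Navier--Stokes approximation}
Setting $F=\mu+\e\sm f$, one finds formally \cite{BGL} that
\begin{equation}\label{hydro}
f\to\Big(\rho+u\cdot v+\theta\frac{|v|^2-3}{2}\Big)\sm\qquad\text{as }\e\to0,
\end{equation}
where
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\eta\Delta u+\gamma e_1,\qquad
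\dv u=0,\qquad u|_{y=\pm1}=0,
\end{equation}
and $\eta>0$ is the viscosity of hard spheres, defined in \eqref{transport}. The
laminar solution is the Poiseuille flow $Ue_1$. Its profile and Reynolds number are
\[
U(y)=\frac{\gamma}{2\eta}(1-y^2),\qquad R=\frac{\gamma}{2\eta^2}.
\]
Infinitesimal perturbations with stream function $e^{ikx+\lambda t}\phi(y)$ obey the
Orr--Sommerfeld equation
\begin{equation}\label{OS}
\eta(\partial_y^2-k^2)^2\phi=(\lambda+ikU)(\partial_y^2-k^2)\phi-ikU''\phi,
\qquad\phi\in H^2_0(I).
\end{equation}

\begin{hypothesis}\label{hyp}
Problem \eqref{OS} has a nonzero solution for some $k>0$ and $\re\lambda>0$.
\end{hypothesis}

This is a condition on $R$ alone. By the theorem of Grenier, Guo, and Nguyen
\cite{GGN}, applied to the parabolic profile, \emph{it holds for all sufficiently
large $R$}. The numerically computed threshold is $R\approx5772$ \cite{O}.

\subsection{Main results}
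Our two theorems concern the laminar state and the waves near it. Solutions are
bounded by a multiple of $(1+|v|)^{-5}\sm$ and satisfy \eqref{B} along almost
every characteristic.

\begin{theorem}[Laminar flow]\label{thm:lam}
For every $\gamma>0$ and all sufficiently small $\e$, problem
\eqref{B}--\eqref{BC} has a steady solution
$F_\e=\mu+\e\sm f_\e(y,v)\ge0$ of mean density one, with
$f_\e\to Uv_1\sm$ in $L^2$ as $\e\to0$. Under Hypothesis \ref{hyp}, there is $k>0$
such that, for all small $\e$, the linearization about $F_\e$ has a nonzero
solution $e^{ikx+\lambda t}\sm f(y,v)$ with $f\in L^2$ and $\re\lambda>0$.
\end{theorem}

\begin{theorem}[Periodic waves]\label{thm:main}
Under Hypothesis \ref{hyp}, there exist $k_*>0$ and $\omega_*\ne0$ with the
following property. For every $\sigma\in(0,\min\{k_*,|\omega_*|\})$ there are
$\e_0,s_0,C>0$ such that, for all $\e\in(0,\e_0)$ and $s\in(0,s_0)$, problem
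\eqref{B}--\eqref{BC} has a solution
\[
F=F_\e(y,v)+\e\sm\,h(kx+\omega t,y,v)\ge0,\qquad
|k-k_*|+|\omega-\omega_*|<\sigma,
\]
of mean density one. The profile $h(\xi,y,v)$ is $2\pi$-periodic in $\xi$. Its
velocity $u=\int v\sm\,h\,dv$ and the $\xi$-average $\bar u$ of $u$ satisfy
\begin{equation}\label{amp}
\|u-\bar u\|_{L^2}\ge s,\qquad\|h\|_{L^2}\le Cs.
\end{equation}
For fixed $s$, every sequence $\e\to0$ has a subsequence along which $(k,\omega)$
converges and $Ue_1+u$ converges in $L^2$ to the profile of a nonstationary
traveling wave of \eqref{NS}.
\end{theorem}

Since $\omega\neq0$, the momentum of $F$ is periodic and nonconstant in time. Thus,
for every large $R$ and all small $\e$, there is a periodic channel in which some
solution of \eqref{B}--\eqref{BC} approaches no steady state, even weakly.

The existence assertion in Theorem \ref{thm:lam} is of a known type \cite{ELM}.
We include a short proof because we need the bounds it gives. The instability and
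Theorem \ref{thm:main} appear to be new. The laminar state is built in Section
\ref{s:lam}, and instability and existence of the waves are proved in Section
\ref{s:LS}. Nonnegativity and convergence are verified in Section \ref{s:last}.

The kinetic estimates combine the moment method of \cite{BGL}, velocity averaging
\cite{GLPS,DL}, and the $L^2$--$L^\infty$ scheme of \cite{Gu,EGKM2}. To allow large
Reynolds numbers, we bound the fluid variables by compactness, one Fourier mode at
a time. The nonlinearity is controlled uniformly in $\e$ by the flux
$\int|v_2||f|^2dv$ through planes parallel to the walls. We then perform an
$SO(2)$-equivariant Lyapunov--Schmidt reduction with the speed as an unknown, as
is done for parabolic and nonlocal systems in \cite{WZ}. The reduced equation is
solved by a winding number argument from topological Hopf bifurcation
\cite{AY,I}, so that simplicity, transversality, and nonresonance of the critical
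eigenvalue are not required.

\subsection{Discussion and open problems}
The theorems give no explicit value of $\e_0$. They do not determine the direction
of bifurcation or the stability of the waves, and the spatial period is an output
of the construction. It would be interesting to find attracting periodic states,
and to find oscillations at Knudsen numbers of order one. A further question is
whether nonuniform wall temperature alone, without a force, can sustain them.

\section{Preliminaries}\label{s:pre}
Throughout, $\gamma$ is fixed and constants are independent of $\e$.

\subsection{The collision operator}
Put
\[
\Gamma(f,g)=\frac{Q(\sm f,\sm g)+Q(\sm g,\sm f)}{2\sm},\qquad
Lf=-2\Gamma(\sm,f)=\nu f-Kf,
\]
where $\nu(v)$ is comparable to $\la v\ra=(1+|v|^2)^{1/2}$. Let $\Gamma^+$ be the
gain part of $\Gamma$, and $K^+=2\Gamma^+(\sm,\cdot)$. Write $\la\cdot,\cdot\ra$
for the bilinear pairing in $v$, $|\cdot|_2$ for the norm of $L^2(\RR^3)$, and
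$|f|_\nu=|\nu^{1/2}f|_2$. With $\|\cdot\|$ the norm of $L^2(I\times\RR^3)$, define
spaces $H$, $H^*$, $X\subset H$, and $Y\subset H^*$ by the norms
\[
\|f\|_\nu=\|\nu^{1/2}f\|,\quad\|g\|_*=\|\nu^{-1/2}g\|,\quad
\|f\|_X=\|\la v\ra^5f\|_{L^\infty},\quad\|g\|_Y=\|g/\nu\|_X.
\]

We use the following standard facts \cite{C,Gl,BGL}. The operator $L$ is
self-adjoint, and its kernel is spanned by $\sm$, $v\sm$, $|v|^2\sm$. If $P$ is the
orthogonal projection onto the kernel and $f^\perp=f-Pf$, then
\[
\la Lf,\bar f\ra\ge c|f^\perp|_\nu^2,\qquad P\Gamma=0,\qquad
2\Gamma(f,g)=L(fg/\sm)\quad\text{for }f,g\in\ker L.
\]
The operator $K$ is compact on $L^2(\RR^3)$, and the integral kernels $\mathsf k$
of $K$ and $K^+$ satisfy
\begin{equation}\label{grad}
\sup_v\int|\mathsf k(v,w)|^2dw<\infty,\qquad
\int|\mathsf k(v,w)|\la w\ra^{-5}dw\le C\la v\ra^{-6}.
\end{equation}
Both $\Gamma$ and $\Gamma^+$ satisfy
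\begin{equation}\label{Gam}
|\nu^{-1/2}\Gamma(f,g)|_2\le C|f|_\nu|g|_\nu,\qquad
\|\Gamma(f,g)\|_Y\le C\|f\|_X\|g\|_X.
\end{equation}
Let $A=(v\otimes v-\frac13|v|^2\mathrm{Id})\sm$ and $B=\frac12v(|v|^2-5)\sm$, and
let $\hat A,\hat B\perp\ker L$ solve $L\hat A=A$, $L\hat B=B$. Then $\hat A$ is
even in $v$, $\hat B$ is odd, and there are $\eta,\kappa>0$ with
\begin{equation}\label{transport}
\la\hat A_{ij},A_{lm}\ra=\eta\big(\delta_{il}\delta_{jm}+\delta_{im}\delta_{jl}
-\tfrac23\delta_{ij}\delta_{lm}\big),\qquad
\la\hat B_i,B_j\ra=\tfrac52\kappa\delta_{ij}.
\end{equation}
We set $\lambda_0=\min\{\eta,\kappa\}$.

Let $E_\tau=\{|v_2|\ge\tau,\ |v|\le1/\tau\}$. Then, as $\tau\to0$,
\begin{equation}\label{Ksmall}
\|K1_{E_\tau^c}\|_{H\to H^*}+\|K1_{E_\tau^c}\|_{X\to Y}
+\|K^+1_{E_\tau^c}\|_{X\to Y}\to0.
\end{equation}
For the first term this follows from compactness. For the other two, use the
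second bound of \eqref{grad} when $|v|$ is large, and the first bound with
Cauchy--Schwarz when $|v|$ is bounded.

The analysis is carried out in the $\e$-dependent norms
\begin{align*}
[f]&=\sup_y\big||v_2|^{1/2}f(y)\big|_2+\e^{-1}\|f^\perp\|_\nu,&
\nn f&=[f]+\e\|f\|_X,\\
\delta(f)&=\|f\|_\nu+\e\|f\|_X,&
N(g)&=\|g^\perp\|_*+\e^{-1}\|Pg\|.
\end{align*}

\begin{lemma}\label{lem:bil}
For $\e\le1$ we have $\|f\|_\nu\le C[f]$, hence $\delta(f)\le C\nn f$, and
\[
N(\Gamma(f,h))\le C\delta(f)[h],\qquad
\e^2\|\Gamma(f,h)\|_Y\le C\delta(f)\nn h.
\]
\end{lemma}

\begin{proof}
All norms on $\ker L$ are equivalent, and $|v_2|\le C\nu$. Therefore
\[
|h(y)|_\nu\le C\big(\big||v_2|^{1/2}h(y)\big|_2+|h^\perp(y)|_\nu\big).
\]
This gives the first claim. With \eqref{Gam} it also gives
$\|\Gamma(f,h)\|_*\le C\|f\|_\nu[h]+C\|f\|_X\|h^\perp\|_\nu$, which is the second.
The third is immediate from \eqref{Gam}.
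\end{proof}

\subsection{The neutral mode}
Call $(k,\lambda)$, $k>0$, an \emph{eigenpair} if \eqref{OS} has a nonzero
solution. Call $(k,\omega)$ \emph{neutral} if $\omega\in\RR$ and $(k,i\omega)$ is
an eigenpair. With $\nabla=(ik,\partial_y,0)$, problem \eqref{OS} is the planar
case of
\begin{equation}\label{LNS}
(\lambda+ikU-\eta\Delta)u+u_2U'e_1+\nabla p=\Psi,\qquad\dv u=0,\qquad
u\in H^1_0(I),
\end{equation}
with $\Psi=0$. Testing with the conjugate of $u$ shows that eigenpairs satisfy
\begin{equation}\label{OSbd}
\re\lambda+\eta k^2\le\max|U'|,\qquad|\im\lambda|\le k\max U+\max|U'|.
\end{equation}
The operator in \eqref{OS} is Fredholm of index zero from $H_0^2$ to $H^{-2}$, and
is polynomial in $(k,\lambda)$. Hence the eigenvalues for each $k$ are discrete.
Locally, the eigenpairs are the zeros of an analytic function of $(k,\lambda)$.

\begin{lemma}\label{lem:neutral}
Under Hypothesis \ref{hyp}, there is a neutral point $(k_*,\omega_*)$ such that:
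\begin{enumerate}
\item no eigenpair has $k\ge k_*$ and $\re\lambda>0$;
\item $(k_*,i\omega_*)$ is a limit of eigenpairs with $\re\lambda>0$;
\item each neutral point with $k\ge k_*$ is isolated among all neutral points;
\item $\omega_*\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set of $k>0$ admitting an eigenvalue with $\re\lambda>0$ is nonempty, open by
Rouch\'e's theorem, and bounded by \eqref{OSbd}. Let $k_*$ be its supremum. Then
(1) holds, and \eqref{OSbd} provides $\omega_*$ satisfying (2).

Suppose (3) fails. The nonisolated neutral points with $k\ge k_*$ form a compact
set. Choose one, $(k_0,\omega_0)$, with $k_0$ maximal. By the Weierstrass
preparation theorem, nearby eigenpairs are the roots of a monic polynomial in
$\omega=\lambda/i$ with coefficients analytic in $k$. On either side of $k_0$, the
roots are convergent series in a fractional power of $|k-k_0|$. One such series
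is real along a sequence $k\to k_0$, so its coefficients are real. The
corresponding monic irreducible factor shares this root with its conjugate, and
therefore equals its conjugate. Thus, for $k$ slightly greater than $k_0$, the roots of this
factor are symmetric about the real axis. By (1), none has $\im\omega<0$, so all
are real. This gives an arc of neutral points with $k>k_0$, contradicting
maximality.

For (4), which is a statement of the kind studied in \cite{R}, suppose that $\phi$
solves \eqref{OS} with $\lambda=0$. Write $\phi=q\psi$ with $q=1-y^2$. Then $\psi$
is smooth and $\psi(\pm1)=0$. The right side of \eqref{OS} is an imaginary multiple
of $(q^2\psi')'-k^2q^2\psi$, so its integral against $\bar\psi$ is imaginary.
Using $\phi''=q\psi''-4y\psi'-2\psi$ and integrating by parts, we obtain
\begin{align*}
0=\re\int_I\bar\psi\,(\partial_y^2-k^2)^2\phi
&=2|\psi'(1)|^2+2|\psi'(-1)|^2+\int_I\big(q|\psi''|^2+4|\psi'|^2\big)\\
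&\quad+\int_I\big(2k^2q|\psi'|^2+2k^2|\psi|^2+k^4q|\psi|^2\big).
\end{align*}
Hence $\phi=0$.
\end{proof}

For $j\ge1$, let $n_j$ be the dimension of the kernel of \eqref{OS} at
$(jk_*,ij\omega_*)$. Then $n_1\ge1$, and $n_j=0$ for large $j$. Choose an
$L^2$-orthonormal basis $u_{j,l}$, $1\le l\le n_j$, of the associated velocity
fields, and put $\Pi_ju=(\int_Iu\cdot\overline{u_{j,l}}\,dy)_l\in\CC^{n_j}$.
Choose smooth planar forces $\psi_{j,l}$ whose curls span a complement to the
range of the Orr--Sommerfeld operator, and put $\Psi_ja=\sum_la_l\psi_{j,l}$.
Consider the \emph{bordered fluid problem} for $(u,a)$:
\begin{equation}\label{border}
\text{\eqref{LNS} holds at $(jk,j\lambda)$ with }\Psi=\Psi_ja,\qquad\Pi_ju=z.
\end{equation}
If $b_1,b_2>0$ are small, it is uniquely solvable for all $j\ge1$ and all
\[
(k,\lambda)\in\cU:=\{k\in\RR,\ |k-k_*|\le b_1,\ |\lambda-i\omega_*|\le b_2\}
\quad\text{with }|j\re\lambda|\le\lambda_0.
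\]
Indeed, $u_3=0$ by the energy identity and Poincar\'e's inequality. For the planar
part, large $j$ are covered by \eqref{OSbd}. The finitely many remaining problems
are invertible at $(k_*,i\omega_*)$ by construction, hence nearby. When $n_j\geq1$, write the
solution as $a=M_j(k,\lambda)z$, taking $jb_2<\lambda_0$. The matrix $M_j$ is
analytic, and is singular exactly when $(jk,j\lambda)$ is an eigenpair. Set
\[
\cR=\{(k,\omega)\in\RR^2:\ |k-k_*|\le b_1,\ |\omega-\omega_*|\le b_2\}.
\]

\begin{lemma}\label{lem:wind}
One can choose $b_1,b_2$ arbitrarily small so that each $M_j(k,i\omega)$ is
invertible on $\partial\cR$. The winding number $d_j$ of its determinant along
$\partial\cR$ then satisfies $d_1\ne0$ and $d_j=0$ for $j\ge2$.
\end{lemma}

\begin{proof}
Choose $b_2$ so that $i\omega_*$ is the only zero of $\det M_j(k_*,\cdot)$ in the
closed disk. Then choose $b_1<k_*/2$ so that there is no zero with
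$|\lambda-i\omega_*|=b_2$ and $|k-k_*|\le b_1$. By Lemma \ref{lem:neutral}(3), we
may also assume that $\det M_j(k,i\omega)$ vanishes in $\cR$ only at its center.

The number of zeros in the half-disk $\re\lambda>0$ is therefore a constant
$m_j^-$ for $k<k_*$ and a constant $m_j^+$ for $k>k_*$. Apply the argument
principle at $k=k_*\pm b_1$, and use the absence of zeros on the semicircles in
between. This gives $|d_j|=|m_j^--m_j^+|$. By Lemma \ref{lem:neutral}(1), $m_j^+=0$
for all $j$ and $m_j^-=0$ for $j\ge2$. By (2), $m_1^->0$.
\end{proof}

We fix such $b_1,b_2$, with $b_1+b_2<\sigma$.

\section{Hydrodynamic Limit}\label{s:hyd}
For $k\in\RR$ and $|\re\lambda|\le\lambda_0$, set
\[
T=\e\lambda+ikv_1+v_2\partial_y+\e^2\gamma\big(\partial_{v_1}-\tfrac12v_1\big).
\]
With $\lambda,ik$ replaced by $\partial_t,\partial_x$, equation \eqref{B} for
$F=\mu+\e\sm f$ reads
\begin{equation}\label{feq}
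Tf+\e^{-1}Lf=\Gamma(f,f)+\e\gamma v_1\sm.
\end{equation}
Condition \eqref{BC} becomes
\begin{equation}\label{fBC}
f(\pm1,v)=\beta_\pm\sm\quad(\pm v_2<0),\qquad
\beta_\pm=\sqrt{2\pi}\int_{\pm v_2>0}f(\pm1,v)\sm\,|v_2|\,dv.
\end{equation}
If $f\in H$ and $Tf\in H^*$, integration along characteristics shows that $f$ has
a trace in $L^2(|v_2|dv)$ at each $y\in\bar I$. Moreover, Green's formula holds:
for $\chi=1$ or $\chi=\operatorname{sgn}v_2$,
\begin{equation}\label{green}
\frac{d}{dy}\int\chi v_2|f|^2dv
=\int\chi\big(2\re(\bar f\,Tf)+(\e^2\gamma v_1-2\e\re\lambda)|f|^2\big)dv.
\end{equation}
The second choice of $\chi$ gives, uniformly in $k$ and $\im\lambda$,
\begin{equation}\label{trace}
\sup_y\big||v_2|^{1/2}f(y)\big|_2\le C(\|f\|_\nu+\|Tf\|_*).
\end{equation}

Let $D$ be the space of such $f$ satisfying \eqref{fBC}, with the graph norm. It
does not depend on $(k,\lambda)$, since $v_1:H\to H^*$ is bounded. For $f\in D$,
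Cauchy--Schwarz shows that the incoming flux of $|f|^2$ at each wall is at most the
outgoing flux. Thus \eqref{green} gives
\begin{equation}\label{accr}
\re\iint\bar f\,Tf\,dv\,dy\ge-C\e\|f\|_\nu^2.
\end{equation}

Put $f_0=Uv_1\sm$. Let $r=r_\e\in X$ be any real family with $\delta(r_\e)\to0$ as
$\e\to0$, and define
\[
\cA(k,\lambda)=T+\e^{-1}L-2\Gamma(f_0+r,\cdot):D\to H^*.
\]
All statements below are for sufficiently small $\e$.

\subsection{Kinetic estimates}

\begin{lemma}\label{lem:en}
If $f\in D$ and $\cA f=g$, then, uniformly in $(k,\lambda)$,
\[
[f]+\|Tf\|_*\le C\big(\|Pf\|+N(g)\big).
\]
\end{lemma}

\begin{proof}
Test with $\bar f$, and use \eqref{accr}, $P\Gamma=0$, and Lemma \ref{lem:bil}:
\[
c\e^{-1}\|f^\perp\|_\nu^2\le C\e\|f\|_\nu^2
+C\big(\|f\|_\nu+\delta(r)[f]+\|g^\perp\|_*\big)\|f^\perp\|_\nu+\|Pg\|\|Pf\|.
\]
Dividing by $\e$ and absorbing terms gives
$\e^{-1}\|f^\perp\|_\nu\le C(\|Pf\|+\delta(r)[f]+N(g))$. By the equation,
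$\|Tf\|_*$ obeys the same bound, and by \eqref{trace} so does $[f]$. Finally, absorb
the term $\delta(r)[f]$.
\end{proof}

The next statement is the averaging lemma of \cite{GLPS,DL} in the form we need.

\begin{lemma}\label{lem:av}
Let $T_n$ correspond to $\e_n\le1$, $k_n\in\RR$, $|\re\lambda_n|\le\lambda_0$.
Suppose $\|f_n\|_\nu+\|T_nf_n\|_*\le C$. Then, for each $\varphi\in L^2(\RR^3)$,
the sequence $\la f_n,\varphi\ra$ is precompact in $L^2(I)$. It tends to zero if
$|k_n|\to\infty$.
\end{lemma}

\begin{proof}
By density, take $\varphi\in C_c^\infty(\{v_2\ne0\})$. By \eqref{trace}, the averages
are then bounded in $L^\infty(I)$. We may therefore multiply $f_n$ by a cutoff in
$C_c^\infty(I)$, which preserves the hypotheses. Drop the index $n$ and take the Fourier
transform in $y$, with dual variable $\zeta$. Then
\[
i\alpha\hat f=\hat S-\e^2\gamma\partial_{v_1}\hat f,\qquad
\alpha=\e\im\lambda+kv_1+\zeta v_2,
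\]
with $S$ bounded in $L^2(\RR\times V)$, where $V=\operatorname{supp}\varphi$.

Suppose $m=|k|+|\zeta|\ge1$. Let $\chi$ be smooth, equal to one on $[-1,1]$, and
supported in $[-2,2]$. The support of $\varphi\chi(m^{-2/3}\alpha)$ has measure
$O(m^{-1/3})$. The function $\varphi(1-\chi(m^{-2/3}\alpha))/\alpha$ and its
$v_1$-derivative are $O(m^{-1/3})$. Splitting $\varphi$ accordingly and integrating
by parts, we find
\[
|\la\hat f(\zeta),\varphi\ra|\le Cm^{-1/6}
\big(\|\hat f(\zeta)\|_{L^2(V)}+\|\hat S(\zeta)\|_{L^2(V)}\big).
\]
Both claims follow from the theorems of Plancherel and Rellich.
\end{proof}

\begin{lemma}\label{lem:inf}
The operator $\cA:D\to H^*$ is Fredholm of index zero. If $f\in D$ and
$\cA f=g\in Y$, then $f\in X$ and, uniformly in $(k,\lambda)$,
\begin{equation}\label{Xbd}
\e\|f\|_X\le C\e^{1/2}[f]+C\e^2\|g\|_Y.
\end{equation}
\end{lemma}

\begin{proof}
Let $\cG$ be the inverse of $T+\nu/\e$ with zero incoming data, obtained by
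integrating along the characteristics $(y-tv_2,\,v-t\e^2\gamma e_1)$. After
conjugation by $\la v\ra^5$, the damping rate along them is at least $\nu/(2\e)$.
Together with \eqref{green}, this gives
\[
\|\cG\|_{Y\to X}+\|\cG\|_{H^*\to H}\le C\e.
\]
Likewise, the homogeneous solution $f_\beta$ with incoming data $\beta_\pm\sm$
satisfies $\|f_\beta\|_X\le C|\beta|$.

Solving $(T+\nu/\e)f=g$ in $D$ amounts to a $2\times2$ linear system for $\beta$.
By \eqref{accr} its solution is unique, so it exists, and
$\|f\|_\nu\le C\e\|g\|_*$. The map $\Gamma(f_0+r,\cdot)$ has norm at most
$C(1+\|r\|_X)=o(1/\e)$, both from $H$ to $H^*$ and from $X$ to $Y$. Hence
$\cA+K/\e$ is invertible. By Lemma \ref{lem:av} and finite rank approximation in $v$,
the map $K:D\to H^*$ is compact. This proves the first claim.

For the second, write
\[
f=f_\beta+\cG g+1_{E_\tau}\e^{-1}\cG Kf+\cB f,\qquad
\cB=1_{E_\tau^c}\e^{-1}\cG K+2\cG\Gamma(f_0+r,\cdot).
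\]
By \eqref{Ksmall}, we can fix $\tau$ so that, for small $\e$, $\|\cB\|\le C$ and
$\|\cB^2\|\le\frac12$ on both $H$ and $X$. Next, $|\beta|\le C[f]$. By \eqref{grad},
$|Kf(y,v)|\le C|f(y)|_2$. So for $v\in E_\tau$, with $f$ extended by zero,
\[
|\e^{-1}\cG Kf(y,v)|\le\frac C\e\int_0^\infty e^{-ct/\e}|f(y-tv_2)|_2\,dt
\le C(\e\tau)^{-1/2}\|f\|.
\]
Thus $\|(1-\cB)f\|_X\le C\e^{-1/2}[f]+C\e\|g\|_Y$. The Neumann series for
$(1-\cB)^{-1}$ converges on both spaces, which gives $f\in X$ and \eqref{Xbd}.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{prop:lim}
Let $\e_n\to0$ and $(k_n,\lambda_n)\to(k,\lambda)$, where $k\ne0$ or $\lambda=0$.
Suppose that $\cA(k_n,\lambda_n)f_n=g_n$ with $\|Pf_n\|$ bounded, and that
\[
g_n^\perp\rightharpoonup g,\qquad
\e_n^{-1}Pg_n\rightharpoonup\Psi\cdot v\sm\qquad\text{in }H^*.
\]
Then a subsequence of $f_n$ converges in $H$ to a function $f$ of the form
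\eqref{hydro}, with $u,\theta\in H_0^1(I)$ and $\nabla(\rho+\theta)=0$. The velocity $u$
solves \eqref{LNS} with force $\Psi-\dv\la\hat A,g\ra$, and
\begin{equation}\label{heat}
(\lambda+ikU-\kappa\Delta)\theta=-\tfrac25\dv\la\hat B,g\ra.
\end{equation}
\end{proposition}

\begin{proof}
By Lemmas \ref{lem:en} and \ref{lem:av}, along a subsequence $f_n\to f=Pf$ and
$\e_n^{-1}f_n^\perp\rightharpoonup\tilde f$ in $H$. By Lemma \ref{lem:bil},
$\Gamma(r,f_n)\to0$ in $H^*$. Therefore
\begin{equation}\label{limeq}
v\cdot\nabla f+L\tilde f=L(f_0f/\sm)+g.
\end{equation}

Let $\varphi\in C_c^\infty(\{v_2\ne0\})$. Testing $T_nf_n$ with $\varphi/v_2$ shows
that $\la f_n,\varphi\ra$ is bounded in $H^1(I)$, so it converges uniformly on
$\bar I$. In particular $\rho,u,\theta\in H^1$. Now take $\varphi$ supported in
the incoming velocities. The numbers $\beta_\pm$ in \eqref{fBC} remain bounded, so
the polynomial $f(\pm1,v)/\sm$ is constant on a half-space. Hence $u=\theta=0$ at
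the walls.

Applying $P$ to \eqref{limeq} gives $\dv u=0$ and $\nabla(\rho+\theta)=0$. It
follows that $v\cdot\nabla f=A:\nabla u+B\cdot\nabla\theta$. Pairing \eqref{limeq}
with $\hat A$ and $\hat B$ then yields
\begin{align*}
\la A,\tilde f\ra&=U\big(e_1\otimes u+u\otimes e_1-\tfrac23u_1\mathrm{Id}\big)
-\eta(\nabla u+\nabla u^T)+\la\hat A,g\ra,\\
\la B,\tilde f\ra&=\tfrac52(U\theta e_1-\kappa\nabla\theta)+\la\hat B,g\ra.
\end{align*}
Let $\rho_n,u_n,\theta_n$ be the coefficients of $Pf_n$. The moments of the
equation against $v\sm$ and $\frac12(|v|^2-5)\sm$, divided by $\e_n$, are
\begin{align*}
\lambda_nu_n+\dv\la A,\e_n^{-1}f_n^\perp\ra+\e_n^{-1}\nabla(\rho_n+\theta_n)
&=\e_n\gamma\rho_ne_1+\e_n^{-1}\la v\sm,g_n\ra,\\
\lambda_n(\tfrac32\theta_n-\rho_n)+\dv\la B,\e_n^{-1}f_n^\perp\ra
&=\e_n\gamma\,u_n\cdot e_1+\tfrac12\e_n^{-1}\la(|v|^2-5)\sm,g_n\ra,
\end{align*}
where derivatives are taken with wave number $k_n$. If $k\ne0$, we eliminate the
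gradient by taking the curl, pass to the limit, and use $\rho=-\theta$. This
gives the stated equations.

If $k=0$, we use the proposition only with $k_n\equiv0$, and we take this as part
of the hypothesis in that case. The gradient is then absent from the first and
third components, in which we pass to the limit directly. The second component
defines $p$, and \eqref{heat} follows because $\lambda=0$.
\end{proof}

Observe that if $\la\hat B,g\ra=0$, then \eqref{heat} forces $\theta=0$, because
$|\re\lambda|\le\kappa$. Then $\rho=0$ if $k\ne0$, and $\rho$ is constant if $k=0$.
We say that $f$ has \emph{zero mass} if $\iint f\sm\,dv\,dy=0$.

\begin{corollary}\label{cor:mean}
For each $g\in Y$ of zero mass, the equation $\cA(0,0)f=g$ has a unique solution
$f\in D$ of zero mass, and $\nn f\le C(N(g)+\e^2\|g\|_Y)$.
\end{corollary}

\begin{proof}
We claim that $\|Pf\|\le CN(\cA f)$ for $f\in D$ of zero mass. Otherwise there are
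$\e_n\to0$ and $f_n$ with $\|Pf_n\|=1$ and $N(\cA f_n)\to0$. In the limit given by
Proposition \ref{prop:lim}, $u_2'=0$, hence $u_2=0$, and then $u_1''=u_3''=0$. So
$u=0$. Also $\theta=0$, and $\rho=0$ by the mass condition. This contradicts $\|Pf_n\|=1$.

By \eqref{fBC}, every element of the range of $\cA(0,0)$ has zero mass. Thus
$\cA(0,0)$ has index zero between the zero mass subspaces. It is injective there,
hence invertible. The bound follows from Lemmas \ref{lem:en} and \ref{lem:inf}.
\end{proof}

\subsection{The laminar state}\label{s:lam}
Let $\cA_0$ denote $\cA(0,0)$ with background $r=0$, acting on functions of zero mass. The
function $f_0$ belongs to $D$ and has zero mass. By \eqref{feq}, $f_0+r$ is a
steady solution if
\[
\cA_0r=g_0+\Gamma(r,r),\qquad
g_0=-U'A_{12}+\Gamma(f_0,f_0)+\e\gamma v_1\sm
-\e^2\gamma(\partial_{v_1}-\tfrac12v_1)f_0.
\]
Here $g_0$ has zero mass and $N(g_0)+\|g_0\|_Y\le C$. So $r_1=\cA_0^{-1}g_0$
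satisfies $\nn{r_1}\le C$.

Apply Proposition \ref{prop:lim} to $r_1$, with $\Psi=\gamma e_1$ and
$g=-U'A_{12}+\Gamma(f_0,f_0)$. By parity, $\la\hat B,g\ra=0$. Up to a gradient,
the limiting force is $(\gamma+\eta U'')e_1=0$. Hence every limit of $r_1$
vanishes. Together with \eqref{Xbd}, this gives $\delta(r_1)\to0$.

By Lemma \ref{lem:bil} and Corollary \ref{cor:mean},
\[
\nn{\cA_0^{-1}\Gamma(f,h)}\le C\delta(f)\nn h.
\]
Since $\Gamma$ is symmetric, the map
$r_2\mapsto\cA_0^{-1}\Gamma(r_1+r_2,r_1+r_2)$ is a contraction of the real ball
$\nn{r_2}\le C'\delta(r_1)$, for suitable $C'$ and small $\e$. Its fixed point gives a
steady solution
\[
f_\e=f_0+r_\e,\qquad r_\e=r_1+r_2,\qquad\delta(r_\e)\to0.
\]
From now on, $\cA$ is taken with this $r_\e$. It is then the linearization of
\eqref{feq} about $f_\e$.

\section{Lyapunov--Schmidt Reduction}\label{s:LS}
We now assume Hypothesis \ref{hyp}, and write $u[f]=\la v\sm,f\ra$.

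\subsection{Preliminary estimates}
The kinetic counterpart of \eqref{border} is
\begin{equation}\label{kborder}
\cA(jk,j\lambda)f=g+\e(\Psi_ja)\cdot v\sm,\qquad\Pi_ju[f]=z,
\end{equation}
where $a$ and $z$ are absent if $n_j=0$.

\begin{proposition}\label{prop:inv}
There are $\e_0,C>0$ with the following property. For $\e<\e_0$, $j\ge1$, and
$(k,\lambda)\in\cU$ with $|j\re\lambda|\le\lambda_0$, problem \eqref{kborder} has a
unique solution $(f,a)\in D\times\CC^{n_j}$ for each $g\in Y$ and
$z\in\CC^{n_j}$, and
\begin{equation}\label{inv}
\nn f+|a|\le C\big(N(g)+\e^2\|g\|_Y+|z|\big).
\end{equation}
For fixed $\e$ and $j$, the solution is continuous in $(k,\lambda)$ in this norm.
For $g=0$, write $a=M_j^\e(k,\lambda)z$. Then $M_j^\e$ is analytic in $\lambda$ and
converges to $M_j$ uniformly on $\cU$ as $\e\to0$.
\end{proposition}

\begin{proof}
We first show that $\|Pf\|+|a|\le C(N(g)+|z|)$ for all solutions with $g\in H^*$.
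If not, there are $\e_n\to0$, indices $j_n$, and parameters as in the statement, with
$\|Pf_n\|+|a_n|=1$ and $N(g_n)+|z_n|\to0$. Pass to a subsequence. If
$j_n\to\infty$, then $a_n$ is eventually absent, and Lemmas \ref{lem:en} and
\ref{lem:av} give $Pf_n\to0$, a contradiction. Otherwise we may take $j_n$ constant
and the parameters and $a_n$ convergent. Proposition \ref{prop:lim} then gives a
limit with $\rho=\theta=0$ and with $(u,a)\ne0$ solving \eqref{border} for $z=0$.
This is again a contradiction.

By Lemma \ref{lem:inf}, the bordered operator has index zero, so it is invertible.
Lemmas \ref{lem:en} and \ref{lem:inf} now give \eqref{inv}. The operator is affine
in $(k,\lambda)$, which gives analyticity. The difference of the solutions at
$(k,\lambda)$ and $(k',\lambda')$ solves \eqref{kborder} with $z=0$ and a source
$\pm j(i(k-k')v_1+\e(\lambda-\lambda'))f\in Y$, so continuity follows from
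\eqref{inv}. Finally, take $g=0$ and any sequence $(\e_n,k_n,\lambda_n)\to(0,k,\lambda)$.
By Proposition \ref{prop:lim}, every limit point of the bounded sequence $a_n$
equals $M_j(k,\lambda)z$. This proves uniform convergence.
\end{proof}

The instability in Theorem \ref{thm:lam} follows at once. By the proof of Lemma
\ref{lem:wind}, $\det M_1(k_*-b_1,\cdot)$ has an isolated zero in the open half-disk
$\re\lambda>0$. By Hurwitz's theorem, so does $\det M_1^\e(k_*-b_1,\cdot)$ for small
$\e$. A null vector $z$ then gives a nonzero $f\in D$ with $\cA(k_*-b_1,\lambda)f=0$.

\subsection{The reduced equation}
For $p=(k,\omega)\in\cR$, we seek a solution $f_\e+h(kx+\omega t,y,v)$ of
\eqref{feq}, where
\[
h=\sum_{j\in\mathbb Z}h_je^{ij\xi},\qquad h_{-j}=\bar h_j,\qquad
\nn h_1:=\sum_j\nn{h_j}<\infty,
\]
and $h_0$ has zero mass. The equations are
$\cA(jk,ij\omega)h_j=\Gamma(h,h)_j$ for $j\ge0$.

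Let $n=\sum_jn_j$. Given $z=(z_j)\in\CC^n$, we first solve
\begin{equation}\label{LS}
\begin{aligned}
\cA(0,0)h_0&=\Gamma(h,h)_0,\\
\cA(jk,ij\omega)h_j&=\Gamma(h,h)_j+\e(\Psi_ja_j)\cdot v\sm,\qquad
\Pi_ju[h_j]=z_j\qquad(j\ge1).
\end{aligned}
\end{equation}
By Corollary \ref{cor:mean}, Proposition \ref{prop:inv}, and Lemma \ref{lem:bil},
this system has the form $h=S_pz+B_p(h,h)$, with $S_p$ linear over $\RR$, $B_p$
bilinear, and
\[
\nn{S_pz}_1\le C|z|,\qquad\nn{B_p(h,h')}_1\le C\nn h_1\nn{h'}_1.
\]
The constant is independent of $\e$ and $p$. By dominated convergence in $j$, both
maps are continuous in $p$ for fixed arguments. The contraction principle gives
$s_0>0$, independent of $\e$, and for $|z|\le s_0$ a unique small solution
$h(p,z)$. It is continuous in $(p,z)$, and $\nn h_1\le C|z|$.

It remains to make $\Phi(p,z):=(a_j)_j$ vanish. By \eqref{inv},
\begin{equation}\label{red}
|\Phi(p,z)-M^\e(p)z|\le C|z|^2,\qquad
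M^\e(p)=\bigoplus_jM_j^\e(k,i\omega).
\end{equation}
By uniqueness, $\Phi$ commutes with the action $z_j\mapsto e^{ij\xi_0}z_j$ of
translations. Let $M(p)=\bigoplus_jM_j(k,i\omega)$. It is invertible on
$\partial\cR$, and $M^\e\to M$. So, after decreasing $\e_0$ and $s_0$,
\begin{equation}\label{rouche}
|\Phi(p,z)-M(p)z|<|M(p)z|\qquad\text{for }p\in\partial\cR,\ 0<|z|\le s_0.
\end{equation}

\begin{proposition}\label{prop:zero}
For every $\e<\e_0$ and $s\in(0,s_0)$, there are $p\in\cR$ and $z$ with $|z|=s$ and
$\Phi(p,z)=0$.
\end{proposition}

\begin{proof}
Let $j_1,\dots,j_n$ be the weights of the action on the coordinates of $\CC^n$,
with $j_1=1$. For $\zeta$ in the unit sphere of $\CC^n$, set
$z(\zeta)=((t\zeta_l)^{j_l})_{l}$, where $t=t(\zeta)>0$ is determined by
$|z(\zeta)|=s$. By equivariance, $\Phi(p,z(\zeta))$ is a continuous section of the
bundle $\bigoplus_l\mathcal O(j_l)$ over $\cR\times\CC P^{n-1}$. The rank of this
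oriented bundle and the dimension of the base both equal $2n$. By \eqref{rouche},
the section does not vanish on the boundary. Its relative Euler number, that is,
the algebraic count of its zeros, depends only on the homotopy class of its
nonvanishing boundary values.

Identify $\cR$ with the unit disk in $\CC$, oriented so that $d_1>0$. By
\eqref{rouche}, we may deform $\Phi$ on the boundary to $M(p)z$. Loops in
$GL_m(\CC)$ are classified by the winding number of the determinant. So, by Lemma
\ref{lem:wind}, we may deform each block further to reach the boundary values of the section
\[
\big(p^{d_1}\zeta_1,\ \zeta_2^{j_2},\ \dots,\ \zeta_n^{j_n}\big).
\]
This section vanishes only at $p=0$, $[\zeta]=[1:0:\dots:0]$, where its index is
$d_1j_2\cdots j_n\ne0$. Hence the original section has a zero.
\end{proof}

At this zero, $F=F_\e+\e\sm h$ solves \eqref{B}--\eqref{BC}. Indeed, the Fourier
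series of $h$ and $\Gamma(h,h)$ converge absolutely in $X$ and $Y$, so the Duhamel
formulas of the individual modes can be summed. The mean density is one, since
$f_\e$ and $h_0$ have zero mass. Bessel's inequality gives
$\|u-\bar u\|_{L^2}\ge|z|=s$, while $\|h\|_{L^2}\le C\nn h_1\le Cs$. This is
\eqref{amp}.

\section{Positivity and convergence}\label{s:last}

\subsection{Positivity}
The laminar state and the waves have the form $F=\mu+\sm G$, with
$\sup_{t,x}\|G\|_X\le C\e+\delta(r_\e)+Cs_0$. After decreasing $\e_0$ and $s_0$,
their nonnegativity follows from the next lemma.

\begin{lemma}
Let $F=\mu+\sm G$ be a real solution of \eqref{B}--\eqref{BC} for all $t\in\RR$. If
$\e$ and $\delta_0=\sup_{t,x}\|G\|_X$ are sufficiently small, then $F\ge0$.
\end{lemma}

\begin{proof}
Write $\max\{-F,0\}=\sm q$ and $m=\sup_{t,x}\|q\|_X\le\delta_0$. Split
$Q(F,F)=Q^+(F,F)-\nu_FF$ into gain and loss terms. For small $\delta_0$, we have
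$\nu_F\ge\nu/2$, and the incoming values in \eqref{BC} are positive. Since
$|F|\le\mu+\sm|G|$,
\[
\mu^{-1/2}Q^+(F,F)\ge-K^+q-2\Gamma^+(q,|G|).
\]
Almost every backward characteristic reaches a wall. Integrating along it, as in
the proof of Lemma \ref{lem:inf}, gives
\[
m\le C\sup_{t,x}\|K^+q+2\Gamma^+(q,|G|)\|_Y
\le C\sup_{t,x}\|K^+q\|_Y+C\delta_0m.
\]
Given $\tau$, we have $F>0$ on $E_\tau$ once $\delta_0$ is small, so that
$q=1_{E_\tau^c}q$. By \eqref{Ksmall}, choosing first $\tau$ and then $\delta_0$
gives $m\le m/2$. Thus $q=0$.
\end{proof}

This completes the proof of Theorem \ref{thm:lam}.

\subsection{Convergence to Tollmien--Schlichting waves}
Fix $s$ and let $\e\to0$ along a sequence. Summing \eqref{Xbd} over the modes shows
that $m_\e=\e\sum_j\|h_j\|_X$ satisfies $m_\e\le C\e^{1/2}+Cm_\e^2$. Since
$m_\e\le Cs_0$, we have $m_\e\to0$, provided $s_0$ was chosen small.

By Lemmas \ref{lem:en} and \ref{lem:av}, we may pass to a subsequence along which
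$(k,\omega)$ converges and each $h_j$ converges in $H$ to some $h_j^0=Ph_j^0$. The
same lemmas give
\[
\lim_{J\to\infty}\ \limsup_{\e\to0}\ \sup_{|j|>J}\delta(h_j)=0.
\]
Because $\nn h_1$ is bounded, it follows that $h\to h^0$ in $L^2$. By Lemma
\ref{lem:bil}, it also follows that the terms with $|l|>J$ in
$\Gamma(h,h)_j=\sum_l\Gamma(h_l,h_{j-l})$ have a sum that is small in $H^*$ for
large $J$ and small $\e$. Each individual term is bounded in $H^*$, and by
\eqref{Gam} converges in $L^1(I;L^2(\nu^{-1}dv))$. Hence
$\Gamma(h,h)_j\rightharpoonup\Gamma(h^0,h^0)_j$ in $H^*$.

With $u^0=u[h^0]$, we have
\[
\la\hat A,\Gamma(h^0,h^0)\ra=\tfrac12\la A,(h^0)^2/\sm\ra
=u^0\otimes u^0-\tfrac13|u^0|^2\mathrm{Id}.
\]
Proposition \ref{prop:lim}, applied to each mode, shows that $Ue_1+u^0$ is the
profile of a traveling wave of \eqref{NS}. The limiting frequency is nonzero, and
the lower bound in \eqref{amp} passes to the limit. So the wave is not stationary,
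and Theorem \ref{thm:main} is proved. \qed

\end{document}
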